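# The Yamabe invariants of 3-manifolds with positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed 3-manifold admitting positive scalar curvature, and let $k$ be the largest order of a finite subgroup of $\pi_1(M)$. We prove that the Yamabe invariant of $M$ is $6(2\pi^2/k)^{2/3}$. This completes the computation of the Yamabe invariant of closed orientable 3-manifolds. We also compute all positive Yamabe invariants of compact orientable 3-manifolds with boundary, and bound the Sobolev constants of asymptotically flat manifolds and half-spaces. The proof combines Ricci flow through singularities with a fixed point argument in the conformal class.

## 1. Introduction

For a compact connected Riemannian 3-manifold $(M,g)$, put
$$E_g(\varphi)=\int_M(8|\nabla\varphi|^2+R\varphi^2)+2\int_{\partial M}H\varphi^2,\qquad Y(g)=\inf_{\varphi\ne0}\frac{E_g(\varphi)}{\|\varphi\|_6^2},\qquad \sigma(M)=\sup_gY(g).$$
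The number $Y(g)$ depends only on the conformal class of $g$, and $\sigma(M)$ is the *Yamabe invariant*. Set
$$\sigma_k=6\,(2\pi^2/k)^{2/3}.$$
By Obata's theorem, a round metric on $S^3/\Gamma$ has $Y=\sigma_{|\Gamma|}$.

### Previous results

* For closed orientable $M$ with $\sigma(M)\le0$, Perelman's work determines $\sigma(M)$ from the volume of the hyperbolic pieces [An, KL1].
* Aubin proved $\sigma(M)\le\sigma_1$ [Au]. Equality holds for $S^3$ and the $S^2$-bundles over $S^1$ [Ko, Sc]. For positive invariants, Kobayashi [Ko] proved
$$\sigma(M_1\#M_2)\ge\min\{\sigma(M_1),\sigma(M_2)\}.\tag{1}$$
* Bray and Neves [BN] proved $\sigma(\mathbb{RP}^3)=\sigma(\mathbb{RP}^2\times S^1)=\sigma_2$. Akutagawa and Neves [AN] extended this to connected sums of these manifolds with each other and with $S^2$-bundles. They also showed that $\sigma(M)\le\sigma_2$ unless $M$ is $S^3$ or a sum of $S^2$-bundles.
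* Schoen [Sc] conjectured that $\sigma(S^3/\Gamma)=\sigma_{|\Gamma|}$. Two recent preprints address this through Poincaré–Einstein fillings of $S^3$: [PE1] treats spherical space forms, and [PE2] treats lens spaces, with rigidity.
* If $\partial M\neq\emptyset$, then $\sigma(M)\le\sigma_2$ [Es]. Equality is known for handlebodies and certain connected sums [Sw, Ya].

Inequality (1) gives no upper bound for a connected sum. For $L(3,1)\#L(3,1)$, for example, the best upper bound I know of was $\sigma_2$.

### Results

**Theorem 1.** *Let $M$ be a closed 3-manifold whose fundamental group contains a subgroup of finite order $k\ge3$. Then $Y(g)\le\sigma_k$ for every metric $g$. Equality holds if and only if $(M,g)$ is conformal to a round $S^3/\Gamma$ with $|\Gamma|=k$.*

Let $k(M)$ denote the largest order of a finite subgroup of $\pi_1(M)$.

**Theorem 2.** *If a closed 3-manifold $M$, orientable or not, admits positive scalar curvature, then*
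$$\sigma(M)=\sigma_{k(M)}.$$
*In particular, (1) is an equality in dimension three. The supremum $\sigma(M)$ is attained if and only if $M$ is a spherical space form.*

**Theorem 3.** *If $X$ is a compact orientable 3-manifold with $\partial X\ne\emptyset$ and $\sigma(X)>0$, then $\sigma(X)=\sigma_{\max\{2,k(X)\}}$.*

**Corollary 4.** *Let $N$ be a one-ended asymptotically flat 3-manifold, or an asymptotically flat half-space as in [XYZ], with $R=0$ and minimal (possibly empty) boundary. If $\pi_1(N)$ has a subgroup of order $k\ge3$, then*
$$\inf_{0\neq\varphi\in C_c^\infty(N)}\frac{\int|\nabla\varphi|^2}{\|\varphi\|_6^2}\le\frac{\sigma_k}{8}.$$
*Test functions need not vanish on $\partial N$. The conformal blow-up of a round $S^3/\Gamma$ with $|\Gamma|=k$ gives equality.*

The new cases are all closed manifolds with infinite fundamental group and $k\geq3$, and all manifolds with boundary and $k\ge3$. For spherical space forms I claim no priority; there the argument gives an independent proof of Schoen's conjecture for $|\Gamma|\geq 3$. Nothing from [PE1, PE2] is used.

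### Method

Monotone quantities along level sets, such as those of Xia, Yin and Zhou [XYZ], compare a manifold with Schwarzschild space. They detect $\sigma_2$ [BN, MY], because the blow-up of $\mathbb{RP}^3$ is a quotient of Schwarzschild space. For $k\ge3$ the model is not rotationally symmetric, and we use Perelman's entropy instead.

Under Ricci flow through singularities, each summand with fundamental group of order $k\ge3$ shrinks to a round point. The conjugate heat flow from that point gives a probability measure $\mu$ on the initial manifold, satisfying a sharp entropy bound. If $\mu$ were the normalized volume measure, this bound would give $Y\le\sigma_k$. We therefore let the initial metric depend on $\mu$ and find a fixed point.

Round extinction of space forms is used in [BK2], and heat kernels on singular flows are studied in [La]. We prove the versions needed here. The fixed point step is modelled on Ky Fan's minimax inequality [Fa].

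**Standing assumptions for §§2–4.** Fix $k\ge3$. Let $M$ be closed and oriented, with exactly $n\ge1$ prime summands whose fundamental group has order $k$. Let $\mathcal R\neq\emptyset$ be the space of metrics on $M$ with $R>0$, in the $C^\infty$ topology.

## 2. Round extinctions

### 2.1. Quoted results

A Ricci flow spacetime $\mathcal M$ is a 4-manifold with a time function, a time vector field $\partial_t$, and metrics on the slices $\mathcal M_t$ that evolve by Ricci flow along $\partial_t$. Slices may be disconnected or incomplete.

We write $\mathcal M^j\to\mathcal M$ if there are time-preserving open embeddings $\Phi^j$ into $\mathcal M^j$, defined near any given compact subset of $\mathcal M$ for large $j$, under which the metrics and time vector fields converge smoothly on compact sets.

**(F1)** [KL2, Theorem 1.3; BK1; BK2, §2]. Each $g\in\mathcal R$ is the initial slice of a unique singular Ricci flow $\mathcal M(g)$. Isometries of the initial slice extend to the flow. On each slab $\mathcal M_{[0,b]}$, the function $R$ is positive and proper, and the slices have bounded volume. Where $R$ is large,
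$$|\mathrm{Rm}|\le CR,\qquad|\nabla R|\le CR^{3/2}.$$
A compact component of a slice evolves by its ordinary maximal Ricci flow.

**(F2)** [BK1; BK2, §2.4]. If $g_j\to g$, then $\mathcal M(g_j)\to\mathcal M(g)$. Along a subsequence we may assume $\Phi^j|_M\to\mathrm{id}$ smoothly, since these maps subconverge to an isometry of $g$, which extends by (F1).

**(F3)** [KL2, Theorem 1.3 and §4]. Scale $g\in\mathcal R$ to be normalized. Let $\mathcal M^j$ be Ricci flows with surgery starting from $g$, with surgery parameters tending to zero. A subsequence converges to $\mathcal M(g)$. No region of bounded curvature is lost: given $b$ and $L$, there is a compact $K\subset\mathcal M(g)$ with $\{t\le b,\ R\le L\}\subset\Phi^j(K)$ for large $j$.

**(F4)** [P2; KL1; MT]. The flows in (F3) have the following properties.

* They become extinct by time $3/(2\min R_g)$, after finitely many surgeries.
* There is $r\in(0,1/10)$, independent of $j$, such that every point with $R\ge r^{-2}$ has a canonical neighborhood. A component consisting of such points is diffeomorphic to $S^3$, $\mathbb{RP}^3$, $\mathbb{RP}^3\#\mathbb{RP}^3$ or $S^2\times S^1$, or else is $\epsilon$-close after scaling to a round space form. Here $\epsilon$ is a small fixed constant.
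* At a surgery time, each component is left untouched, discarded whole, or cut and capped. Just before a component is discarded, it has $R\ge L_j$ everywhere, where $L_j\to\infty$.
* A component is cut only if curvature blows up on a proper part of it. It is then the connected sum of the resulting components and copies of $S^2\times S^1$ and $\mathbb{RP}^3$. Each resulting component contains a nearly cylindrical region.

### 2.2. Counting branches

Consider compact components of time slices that have $\mathrm{Ric}>0$ and fundamental group of order $k$. Identify two of them if one flows into the other, and call an equivalence class a *branch*.

A branch $e$ is thus an ordinary Ricci flow $(C_t)_{t\in I}$. Put $T(e)=\sup I$. In a singular flow, Hamilton's theorem [Ha] shows that $C_t$ shrinks to a round point as $t\uparrow T(e)$. In particular,
$$\operatorname{diam}C_t\to0,\qquad \min_{C_t}R\to\infty,\qquad s(t):=\operatorname{Vol}(C_t)^{-1/3}\int_{C_t}R\to\sigma_k.\tag{2}$$

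Suppose $\mathcal M^j\to\mathcal M(g)$ as in (F2) or (F3). If $J\subset I$ is a compact interval and $j$ is large, the sets $\Phi^j(C_t)$, $t\in J$, are compact components with $\mathrm{Ric}>0$ that flow into one another. So $e$ determines a branch $e^j$ of $\mathcal M^j$.

**Lemma 5.** *We have $T(e^j)\to T(e)$. If $e_1\neq e_2$, then $e_1^j\ne e_2^j$ for large $j$.*

*Proof.* For $t\in I$ and large $j$, the maximum principle for $R$ gives
$$t\le T(e^j)\le t+\frac{3}{2\min_{\Phi^j(C_t)}R}.$$
The first claim follows from (2), and it separates branches with different extinction times. Distinct branches with the same extinction time are distinct components of a common slice, and so are their images. ∎

**Lemma 6.** *For every $g\in\mathcal R$, the flow $\mathcal M(g)$ has exactly $n$ branches.*

*Proof.* Take $\mathcal M^j$ as in (F3), with $j$ large. By (F4) and uniqueness of prime decomposition, a summand of order $k$ can disappear only as a whole discarded component, which is nearly round. Conversely, by Hamilton's theorem a branch is never cut, so it is eventually discarded whole. Hence $\mathcal M^j$ has exactly $n$ branches. By Lemma 5, $\mathcal M(g)$ has at most $n$.

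Follow a branch of $\mathcal M^j$ backward from the time it is discarded, for as long as it meets no surgery and has $R>2r^{-2}$ everywhere. Let $t_*$ be the infimum of the times reached. By (F4) the component is $\epsilon$-round after $t_*$, so it is $2\epsilon$-round at $t_*$. It therefore contains no nearly cylindrical region, and was not produced by cutting at time $t_*$. Also $t_*>0$, because $g$ is normalized. It follows that $\min R=2r^{-2}$ on this slice. By near-roundness, the slice satisfies
$$R\le3r^{-2},\qquad\mathrm{Ric}\ge\tfrac12r^{-2}.$$

By (F3), for large $j$ this slice is $\Phi^j(C_{t_*})$ for some branch $e=(C_t)_{t\in I}$ of $\mathcal M(g)$, with $R\le4r^{-2}$ and $\mathrm{Ric}\ge\frac14r^{-2}$ on $C_{t_*}$. For each of the finitely many $e$, properness of $R$ shows that these bounds confine $t_*$ to a fixed compact subinterval of $I$. So the given branch is $e^j$. Thus $e\mapsto e^j$ is onto for large $j$. ∎

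## 3. Extinction measures

Let $\mathcal P$ be the set of absolutely continuous probability measures on $M$, viewed as a closed convex subset of $L^1$. For $g\in\mathcal R$ and $\mu=u^2\,dv_g\in\mathcal P$ with $u\geq0$, define
$$G(g,\mu)=\int_M\left(4|\nabla u|^2+Ru^2-\sigma_ku^{10/3}\right)dv_g.$$
Set $G=+\infty$ if $u\notin H^1$. Write $\mathrm{Sym}^n\mathcal P$ for the space of unordered $n$-tuples in $\mathcal P$, with repetitions allowed.

**Proposition 7.** *There is a continuous map $\Psi:\mathcal R\to\mathrm{Sym}^n\mathcal P$ such that $G(g,\mu)\le0$ for every $\mu\in\Psi(g)$.*

Fix $g\in\mathcal R$, a branch $e=(C_t)_{t\in I}$ of $\mathcal M=\mathcal M(g)$, and an interior point $b$ of $I$. Put
$$\Box=\partial_t-\Delta,\qquad\Box^*=-\partial_t-\Delta+R.$$
For smooth $w$ and compactly supported smooth $\chi$ on $\mathcal M_{[0,b]}$,
$$\frac d{dt}\int_{\mathcal M_t}\chi w=\int_{\mathcal M_t}\big(w\,\Box\chi-\chi\,\Box^*w\big).\tag{3}$$
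Double integrals are over $\mathcal M_{[0,b]}$ unless indicated otherwise.

Let $\eta=\eta_0(R/L)$, where $\eta_0$ is a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $A_L=\{L\le R\le2L\}$. By (F1), $\eta$ has compact support. Since $\Box R=2|\mathrm{Ric}|^2$, for large $L$ we have
$$|\nabla\eta|^2+|\Box\eta|\le CL\,\mathbf 1_{A_L}.\tag{4}$$
Constants $C$ in this section do not depend on $L$.

Call a smooth function $v\ge0$ on $\mathcal M_{[0,b]}$ *admissible* if
$$\Box^*v=0,\qquad m(t):=\int_{\mathcal M_t}v\le1\ \text{ for all }t,\qquad\int_{C_b}v=1.$$
Such a function vanishes on $\mathcal M_b\setminus C_b$.

**Lemma 8.** *An admissible $v$ has $m\equiv1$ and $\iint|\mathrm{Ric}|^2v<\infty$. It is determined by its values on $C_b$.*

*Proof.* Choose a smooth, concave, nondecreasing function $h$ with $h(x)=x$ for $x\le1$ and $h(x)=2$ for $x\ge3$. Then $\chi=2L-Lh(R/L)$ has compact support, $0\le\chi\le2L$, and
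$$\Box\chi=-2h'|\mathrm{Ric}|^2+L^{-1}h''|\nabla R|^2\le-2|\mathrm{Ric}|^2\,\mathbf 1_{\{R\le L\}}.$$
Integrate (3) over $[a,b]$. For $L\ge\max_{C_b}R$ we obtain
$$2L\,(1-m(a))+2\iint_{\{t\ge a,\,R\le L\}}|\mathrm{Ric}|^2v\le\int_{C_b}Rv.$$
Letting $L\to\infty$ proves the first two claims. Since $R^2\le3|\mathrm{Ric}|^2$, it follows that
$$\varepsilon_L^2:=L^2\iint_{A_L}v\longrightarrow0.\tag{5}$$

If two admissible functions $v,v'$ agree on $C_b$, then $w=|v-v'|$ vanishes at time $b$ and satisfies $\Box^*w\le0$ weakly. By (3)–(5),
$$\int_{\mathcal M_a}\eta w\le CL\iint_{A_L}(v+v')\to0.$$
Hence $w=0$. ∎

**Lemma 9.** *There is an admissible $v=v^b$ that is constant on $C_b$. At time $0$ it is positive and satisfies*
$$\int_M\Big(\frac{|\nabla v|^2}{v}+Rv\Big)\le s(b)\int_Mv^{5/3}.\tag{6}$$

*Proof.* **Existence.** Fix a large $L$. By properness of $R$, we can divide $[0,b]$ into short intervals, over each of which $\{R\le L\}$ lies inside a compact product domain with smooth lateral boundary.

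Start from $1/\operatorname{Vol}(C_b)$ on $C_b$ and zero elsewhere. Solve $\Box^*v=0$ backward on these domains in turn, with zero lateral data. At each step, take as terminal data the previous solution, extended by zero and restricted to the new domain.

The result solves the equation on $\{R<L\}$ and has mass at most $1$. It lies between $0$ and $1/\operatorname{Vol}(C_b)$, because $R>0$. Near time $b$ it is the ordinary solution on the branch, extended by zero. Interior estimates give a bounded admissible limit as $L\to\infty$. By Lemma 8 and the strong maximum principle, $v>0$ on $\mathcal M_0=M$.

**The localized entropy identity.** Let $\tau=\tau_0-t$, with $\tau_0>b$. On $\{v>0\}$, write $v=(4\pi\tau)^{-3/2}e^{-f}$ and put
$$P=\big[\tau(2\Delta f-|\nabla f|^2+R)+f-3\big]v,\qquad S=\mathrm{Ric}+\nabla^2f-\frac{g}{2\tau}.$$
Perelman's pointwise identity [P1, Proposition 9.1] is $\Box^*P=-2\tau|S|^2v$. Extend $P$ and $|S|^2v$ by zero to $\{v=0\}$. For large $L$, we claim that
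$$\int_{C_b}P-\int_MP=\iint2\tau\eta^4|S|^2v+\iint P\,\Box(\eta^4),\tag{7}$$
with all terms finite.

Only the zero set of $v$ needs attention. By a partition of unity, it suffices to justify the integrated form of (3) for $w=P$ and for $\chi\ge0$ supported in a product box with connected slices. Suppose $v$ has a zero in the box but does not vanish identically there. By the strong maximum principle, there is $t_1$ such that in the box $v>0$ for $t<t_1$ and $v=0$ for $t\ge t_1$. For $t<t_1$,
$$P=\tau\Big(-2\Delta v+\frac{|\nabla v|^2}v+Rv\Big)-v\log v-\Big(3+\tfrac32\log4\pi\tau\Big)v.$$
A nonnegative function satisfies $|\nabla v|^2\le C\|v(\cdot,t)\|_{C^2}\,v$ on interior compact sets. Hence $P\to0$ locally uniformly as $t\uparrow t_1$. Integrate (3) up to a time $t<t_1$ and apply monotone convergence to the term containing $|S|^2v$. This proves (7).

**Removing the cutoff.** Put $D=\iint\eta^4|S|^2v$. Lemma 8 gives
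$$\iint\eta^4|\nabla^2f|^2v\le C(D+1).$$
On each component of a slice where $v>0$, integration by parts gives
$$\int\eta^4|\nabla f|^4v=\int\operatorname{div}\big(\eta^4|\nabla f|^2\nabla f\big)\,v\le C\int\big(\eta^4|\nabla f|^2|\nabla^2f|+\eta^3|\nabla\eta||\nabla f|^3\big)v.$$
By Young's inequality, (4) and (5), we conclude that $\iint\eta^4|\nabla f|^4v\le C(D+1)$.

Next, $|\Box(\eta^4)|\le CL\eta^2\mathbf 1_{A_L}$. Since $v$ is bounded, $v|\log v|\le Lv+e^{-L/2}$ for large $L$. The Cauchy–Schwarz inequality and the volume bound in (F1) now give
$$\Big|\iint P\,\Box(\eta^4)\Big|\le C\varepsilon_L(D+1)^{1/2}+C\varepsilon_L^2+CLe^{-L/2}\le\tau(b)D+o(1).$$
Insert this in (7) and let $L\to\infty$. We obtain $\int_MP\le\int_{C_b}P$.

**Choice of $\tau_0$.** At times $0$ and $b$, put $F=\int(|\nabla v|^2/v+Rv)>0$ and $\mathcal N=\int v\log v$. Then
$$\int P=\tau F-\mathcal N-\tfrac32\log(4\pi\tau)-3.$$
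As a function of $\tau>0$, this is smallest at $\tau=3/(2F)$. Its minimum is $\frac32\log(Fe^{-2\mathcal N/3})$ plus a universal constant. Choosing $\tau_0=b+3/(2F(b))$, we find
$$F(0)e^{-2\mathcal N(0)/3}\le F(b)e^{-2\mathcal N(b)/3}=s(b).$$
Jensen's inequality gives $e^{2\mathcal N(0)/3}\le\int_Mv^{5/3}$, which proves (6). ∎

*Proof of Proposition 7.* Let $T=T(e)$. Call $v\geq0$ an *extinction solution* for $e$ if it solves $\Box^*v=0$ on $\mathcal M_{[0,T)}$, has mass at most $1$ on each slice, and has mass $1$ on $C_t$ for all $t\in I$.

For nonnegative solutions, a mass bound gives local bounds on all derivatives. These hold up to $t=0$, since the equation runs backward in time. Also, mass on the compact components $C_t$ is conserved. So the functions $v^b$ subconverge, as $b\uparrow T$, to an extinction solution $v$.

Put $\mu_e=v|_{t=0}\,dv_g$. By Lemma 8 this is a probability measure, and its density is positive by the strong maximum principle. By (2) and (6), $G(g,\mu_e)\le0$.

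The extinction solution is unique. Indeed, let $v,v'$ be two, fix $a\in I$, and solve $\Box\phi=0$ forward on the branch with arbitrary smooth data on $C_a$. Since $\Box|\nabla\phi|^2=-2|\nabla^2\phi|^2$, the gradient of $\phi$ stays bounded. The integral $\int_{C_t}\phi\,(v-v')$ is constant in $t$, and its absolute value is at most $C\operatorname{diam}C_t\to0$. Thus $v=v'$ on $C_a$, and Lemma 8 gives $v=v'$ everywhere.

By Lemma 6, the measures $\mu_e$ form an element $\Psi(g)\in\mathrm{Sym}^n\mathcal P$. To prove continuity, let $g_j\to g$ and pass to a subsequence as in (F2). By Lemmas 5 and 6, $e\mapsto e^j$ is a bijection for large $j$, and $T(e^j)\to T(e)$.

Pull back the extinction solution of $e^j$ by $\Phi^j$. The same local estimates give a subsequence converging smoothly on compact subsets of $\mathcal M_{[0,T)}$. The limit has mass at most $1$ on each slice and mass $1$ on each $C_t$, so it is the extinction solution of $e$. Hence $\mu_{e^j}\to\mu_e$. This applies to every subsequence, so $\Psi(g_j)\to\Psi(g)$. ∎

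## 4. The fixed point argument

For $\gamma\in\mathcal R$ and $\mu=\rho\,dv_\gamma\in\mathcal P$, define
$$\Lambda(\gamma,\mu)=\inf_{\varphi\in H^1}\frac{E_\gamma(\varphi)}{\int\rho^{2/3}\varphi^2\,dv_\gamma},$$
the infimum being over functions with nonzero denominator. This is conformally invariant in $\gamma$. Hölder's inequality gives
$$\Lambda(\gamma,\mu)\ge Y(\gamma).\tag{8}$$

Since $\rho^{2/3}\in L^{3/2}$, the denominator is a compact quadratic form on $H^1$, and it depends norm-continuously on $\mu\in\mathcal P$. So $\Lambda$ is an isolated first eigenvalue, which is simple by the maximum principle. By perturbation theory for simple eigenvalues, $\Lambda$ is differentiable in $\gamma$, and both $\Lambda$ and $\partial_\gamma\Lambda$ are jointly continuous in $(\gamma,\mu)$.

**Lemma 10.**

1. *$G$ is lower semicontinuous on $\mathcal R\times\mathcal P$. If $K\subset\mathcal R$ is compact, then $\{\mu: G(\gamma,\mu)\le0\text{ for some }\gamma\in K\}$ is relatively compact in $\mathcal P$.*
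2. *For smooth $y>0$, the scalar curvature of $y^{-1}\gamma$ is pointwise concave in $y$. If $G(\gamma,\mu)<\infty$, then $G(y^{-1}\gamma,\mu)$ is also concave in $y$.*
3. *If $G(\gamma,\mu)<\infty$ and $\Lambda(\gamma,\mu)>\sigma_k$, there is a smooth $y>0$ with $y^{-1}\gamma\in\mathcal R$ and $G(y^{-1}\gamma,\mu)>0$.*

*Proof.* Write $\mu=\rho\,dv_\gamma=u^2\,dv_\gamma$.

**1.** Since $\|u\|_2=1$, Hölder's inequality and Aubin's Sobolev inequality [Au] give, for every $\delta>0$,
$$\int u^{10/3}\le\|u\|_6^2\le\Big(\frac8{\sigma_1}+\delta\Big)\|\nabla u\|_2^2+C_\delta.$$
Because $k\ge3$, we have $8\sigma_k/\sigma_1=8k^{-2/3}<4$. Therefore
$$G(\gamma,\mu)\ge c\|u\|_{H^1}^2-C$$
with $c>0$, uniformly for $\gamma\in K$. Both claims follow from weak lower semicontinuity of the Dirichlet integral and the compact embedding $H^1\subset L^{10/3}$.

**2.** The conformal change formula gives
$$R_{y^{-1}\gamma}=yR_\gamma+2\Delta y-\frac52\frac{|\nabla y|^2}y.$$
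The density of $\mu$ with respect to $y^{-1}\gamma$ is $(uy^{3/4})^2$. Substituting and integrating by parts,
$$G(y^{-1}\gamma,\mu)=\int\Big[y\big(4|\nabla u|^2+R_\gamma u^2-\sigma_ku^{10/3}\big)+2u\langle\nabla u,\nabla y\rangle-\frac{u^2|\nabla y|^2}{4y}\Big]dv_\gamma.$$
Both expressions are concave in $y$, because $(y,p)\mapsto|p|^2/y$ is convex.

**3.** Let $L_\gamma=-8\Delta+R_\gamma$. Take a first eigenfunction $w\ge0$, so that $L_\gamma w=\Lambda\rho^{2/3}w$. Since $\rho\in L^3$ and $w\in L^6$, the right side lies in $L^2$. Thus $w\in H^2\subset C^0$. Also $w>0$, because the Green function of $L_\gamma$ is positive.

Choose smooth positive $q_j\to\Lambda\rho^{2/3}w$ in $L^2$, and put $w_j=L_\gamma^{-1}q_j$. Then $w_j\to w$ uniformly, and $w_j^4\gamma$ has scalar curvature $q_jw_j^{-5}>0$. Dropping the gradient term in the definition of $G$,
$$G(w_j^4\gamma,\mu)\ge\int\big(\rho\,q_jw_j^{-5}-\sigma_k\rho^{5/3}w_j^{-4}\big)dv_\gamma\longrightarrow(\Lambda-\sigma_k)\int\rho^{5/3}w^{-4}dv_\gamma>0.$$
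Take $y=w_j^{-4}$ with $j$ large. ∎

**Lemma 11.** *If $Q\subset\mathcal P$ is compact and $\Theta:\mathcal P\to\mathrm{Sym}^nQ$ is continuous, then $\mu\in\Theta(\mu)$ for some $\mu$.*

*Proof.* Maxwell's Lefschetz theorem for symmetric products [Ma] implies the following: for a compact convex polytope $B$, every continuous map $\theta:B\to\mathrm{Sym}^nB$ has a point $x\in\theta(x)$.

Let $B$ be the convex hull of a finite $\delta$-net in $Q$. A partition of unity gives a continuous map $p:Q\to B$ moving points by at most $2\delta$. Apply Maxwell's theorem to $\mathrm{Sym}^n(p)\circ\Theta|_B$. We obtain $\mu_\delta$ within $2\delta$ of a member of $\Theta(\mu_\delta)$. Let $\delta\to0$ and use compactness of $Q$. ∎

**Proposition 12.** *Let $\gamma:\mathcal P\to\mathcal R$ be continuous, with image in a compact set $K\subset\mathcal R$. Then some $\mu\in\mathcal P$ satisfies*
$$G(\gamma(\mu),\mu)\le0\qquad\text{and}\qquad\Lambda(\gamma(\mu),\mu)\le\sigma_k.$$

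*Proof.* Suppose not. The set $Z=\{\mu:G(\gamma(\mu),\mu)\le0\}$ is compact by Lemma 10(1), and Lemma 10(3) applies at each of its points. By lower semicontinuity, there are open sets $O_1,\dots,O_l$ covering $Z$, smooth functions $y_i>0$, and $c>0$ such that
$$R_{y_i^{-1}\gamma(\mu)}\ge c,\qquad G(y_i^{-1}\gamma(\mu),\mu)>0\qquad\text{for }\mu\in O_i.$$
After decreasing $c$, the same holds for $O_0=\mathcal P\setminus Z$ and $y_0=1$.

Take a partition of unity $(\theta_i)$ subordinate to $O_0,\dots,O_l$, and set
$$g(\mu)=\Big(\sum_i\theta_i(\mu)\,y_i\Big)^{-1}\gamma(\mu).$$
By Lemma 10(2),
$$R_{g(\mu)}\ge c\qquad\text{and}\qquad G(g(\mu),\mu)>0\qquad\text{for all }\mu\in\mathcal P.$$
The second inequality is trivial when $G=+\infty$, a condition that does not depend on the metric.

The map $g(\cdot)$ is continuous. It takes values in the compact subset of $\mathcal R$ consisting of the metrics $y^{-1}\gamma'$ with $y\in\operatorname{conv}\{y_i\}$, $\gamma'\in K$ and $R\ge c$. So Lemma 11 applies to $\Psi\circ g$, and gives $\mu\in\Psi(g(\mu))$. Proposition 7 then gives $G(g(\mu),\mu)\le0$, a contradiction. ∎

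## 5. Closed manifolds

We need two standard facts.

**Topology.** A closed 3-manifold with positive scalar curvature is a connected sum of spherical space forms, $S^2$-bundles over $S^1$, and copies of $\mathbb{RP}^2\times S^1$.

The orientable case is due to Perelman [P2]. For the non-orientable case, decompose along essential spheres and two-sided projective planes. The capped orientation covers of the pieces are irreducible summands of the orientation cover, so the pieces have finite fundamental group. By [Ep, Li] and the Poincaré conjecture, each non-orientable piece is a punctured $\mathbb{RP}^2\times[0,1]$. This gives the list.

By Kurosh's theorem, a finite subgroup of $\pi_1$ is conjugate into the group of one summand. If its order is at least $3$, that summand is a spherical space form.

**Aubin's covering lemma** (see [AN]). If $Y(g)>0$ and $\tilde g$ is the lift of $g$ to a nontrivial finite connected cover, then $Y(g)<Y(\tilde g)$.

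To see this, assume $R_g>0$ and let $\varphi>0$ be a Yamabe minimizer on the cover. Let $\psi(x)$ be the $\ell^6$ norm of $\varphi$ on the fibre over $x$. Then $\|\psi\|_6=\|\varphi\|_6$. Moreover $\psi^2<\sum\varphi^2$ and $|\nabla\psi|^2\le\sum|\nabla\varphi|^2$, with sums over the fibre. Hence $E_g(\psi)<E_{\tilde g}(\varphi)$.

### Proof of Theorem 1

We may assume $Y(g)>0$ and, after a conformal change, $R_g>0$. Then $M$ has a spherical summand whose group has order $k'\ge k$. Since $\sigma_k$ strictly decreases in $k$, it suffices to treat $k'=k$. If $M$ is non-orientable, its orientation cover has the same summand and strictly larger $Y$. So we may assume that $M$ satisfies the standing assumptions.

**The inequality.** Apply Proposition 12 to the constant map $\gamma\equiv g$. By (8),
$$Y(g)\le\Lambda(g,\mu)\le\sigma_k.$$

**Equality.** Suppose that $Y(g)=\sigma_k$ and that no metric conformal to $g$ is Einstein. The set
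$$\mathcal K=\{\mu:G(g,\mu)\le0,\ \Lambda(g,\mu)=\sigma_k\}$$
is compact.

Let $\mu=\rho\,dv_g\in\mathcal K$, and let $\varphi\ge0$ be its first eigenfunction, with $\|\varphi\|_6=1$. Then
$$\sigma_k\le E_g(\varphi)=\sigma_k\int\rho^{2/3}\varphi^2\le\sigma_k.$$
So $\varphi$ is a Yamabe minimizer, hence smooth and positive. Equality in Hölder's inequality gives $\rho=\varphi^6$. Thus $\hat g=\varphi^4g$ has constant scalar curvature and volume measure $\mu$, and the first eigenfunction for $(\hat g,\mu)$ is $1$.

Let $B\not\equiv0$ be the trace-free Ricci tensor of $\hat g$. Varying $\hat g$ in the direction $-B$ preserves the volume form to first order. The first variation of total scalar curvature and conformal invariance of $\Lambda$ therefore give
$$\partial_\gamma\Lambda(g,\mu)[-\varphi^{-4}B]=\partial_\gamma\Lambda(\hat g,\mu)[-B]=\int|B|^2_{\hat g}\,dv_{\hat g}>0.$$
By compactness of $\mathcal K$ and a partition of unity, there is a continuous map $h$ from $\mathcal P$ to the convex hull of finitely many smooth symmetric tensors such that
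$$\partial_\gamma\Lambda(g,\mu)[h(\mu)]>0\qquad\text{for all }\mu\in\mathcal K.\tag{9}$$

For small $\delta>0$, apply Proposition 12 to $\gamma(\mu)=g+\delta h(\mu)$. Together with (8), this gives $\mu_\delta$ with
$$G(g+\delta h(\mu_\delta),\mu_\delta)\le0,\qquad\Lambda(g+\delta h(\mu_\delta),\mu_\delta)\le\sigma_k\le\Lambda(g,\mu_\delta).$$
By Lemma 10(1) and continuity of $\Lambda$, a subsequence of $\mu_\delta$ converges as $\delta\to0$ to some $\mu\in\mathcal K$. The mean value theorem and continuity of $\partial_\gamma\Lambda$ give $\partial_\gamma\Lambda(g,\mu)[h(\mu)]\le0$. This contradicts (9).

So $g$ is conformal to an Einstein metric, which in dimension three has constant positive curvature. Thus $M=S^3/\Gamma$ and $Y(g)=\sigma_{|\Gamma|}$, which forces $|\Gamma|=k$. The converse is Obata's theorem. ∎

### Proof of Theorem 2

Let $k=k(M)$. Every prime summand of $M$ has Yamabe invariant at least $\sigma_k$, by the round metrics and [Ko, Sc, BN]. So (1) gives $\sigma(M)\ge\sigma_k$. The reverse inequality is Aubin's for $k=1$, is [AN, Corollary 2.3] for $k=2$, and is Theorem 1 for $k\ge3$.

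On a spherical space form, the round metric attains $\sigma_k$. Otherwise $\pi_1(M)$ is infinite and residually finite, so a subgroup of order $k$ lies in a proper subgroup of finite index. The corresponding cover $\tilde M$ has $k(\tilde M)=k$. The covering lemma gives $Y(g)<Y(\tilde g)\le\sigma_k$ whenever $Y(g)>0$. ∎

## 6. Boundaries and asymptotically flat ends

### Proof of Theorem 3

**Upper bound.** This part does not use orientability. Escobar [Es] gives $\sigma(X)\le\sigma_2$. Suppose $\pi_1(X)$ has a subgroup of order $k\ge3$. Since $X$ is a retract of its double $DX$, so does $\pi_1(DX)$.

Let $Y(g)>0$, and choose a conformal representative with $R>0$ and $H=0$. For a function $\varphi$ on $DX$, let $a_1,a_2$ be the integrals of $\varphi^6$ over the two halves. Then
$$\int_{DX}(8|\nabla\varphi|^2+R\varphi^2)\ge Y(g)\big(a_1^{1/3}+a_2^{1/3}\big)\ge Y(g)\|\varphi\|_{L^6(DX)}^2.$$

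Because $H=0$, Miao's smoothing [Mi, Proposition 3.1] gives metrics $g_\delta$ on $DX$ that converge uniformly to the doubled metric and have uniformly bounded scalar curvature. They agree with the doubled metric outside a shrinking collar of $\partial X$. Their scalar curvatures therefore converge in $L^{3/2}$, and so $Y(g_\delta)\ge Y(g)-o(1)$. Theorem 1 gives $Y(g)\le\sigma_k$.

**Lower bound.** Since $\sigma(X)>0$, there is a metric with $R>0$ and $H>0$. By Carlotto and Li [CL], $X$ is an interior connected sum of handlebodies, spherical space forms and copies of $S^2\times S^1$. Handlebodies have invariant $\sigma_2$ [Sw]. Inequality (1), whose proof is local to the connecting neck, also holds for interior sums when summands have boundary [Ya]. Hence $\sigma(X)\ge\min\{\sigma_2,\sigma_{k(X)}\}$. ∎

### Proof of Corollary 4

On $\{j\le|x|\le2j\}$, interpolate between $g$ and the Euclidean metric. This gives metrics $g_j$ that are Euclidean near infinity and converge uniformly to $g$. Their scalar and boundary mean curvatures are supported in this annulus, and
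$$\|R_{g_j}\|_{L^{3/2}(N)}+\|H_{g_j}\|_{L^2(\partial N)}\to0.$$
The Sobolev and trace inequalities on the end give
$$E_{g_j}(\varphi)\ge(8-o(1))\int|\nabla\varphi|_g^2\,dv_g,$$
uniformly in $\varphi\in C_c^\infty(N)$.

By inversion, $(N,g_j)$ is conformal to a smooth compact manifold with one point removed. That manifold has the same fundamental group, and a point has zero capacity. Theorem 1 and the upper bound just proved give $\inf E_{g_j}(\varphi)/\|\varphi\|_6^2\le\sigma_k$. Now let $j\to\infty$. Equality for the blow-up of $S^3/\Gamma$ follows from conformal invariance. ∎
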